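# The Abrikosov lattice is the ground state of the Ginzburg–Landau energy at large finite κ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the triangular Abrikosov lattice is the exact ground state of the full magnetic Ginzburg–Landau energy in the plane, and the only periodic one, for all flux densities $b_1\le b\le c_\star\kappa^2$. Here $b_1>0$ is arbitrary and $c_\star>0$ depends only on $b_1$. The proof reduces the energy to a point-charge interaction, with an error that is a small multiple of the squared strain plus the number of defects. It uses the recently proved universal optimality of the triangular lattice, except at small flux densities, where classical results suffice.

## 1. Introduction

### 1.1 The problem and the result

On a flat torus $T=\mathbb R^2/\Gamma$, the Ginzburg–Landau energy is
$$
\mathcal E_T(u,A)=\frac12\int_T|\nabla_Au|^2+h^2+\frac{\kappa^2}{2}(1-|u|^2)^2,\qquad \nabla_A=\nabla-iA,\quad h=\operatorname{curl}A .
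$$
A *configuration* is a locally $H^1$ pair $(u,A)$ on the plane that is $\Gamma$-periodic up to gauge transformations. Its flux is $\int_Th=2\pi N$ with $N\in\mathbb Z$.

The prediction of Abrikosov [1], corrected by Kleiner, Roth and Autler [2], is that for $\kappa>1/\sqrt2$ and mean flux density $0<b<\kappa^2$ the ground state is a triangular lattice of vortices.

Let $(u_b,A_b)$ be a minimizer with $N=1$ when $\Gamma$ is the triangular lattice of covolume $2\pi/b$. Let $e_\triangle$ be its energy per unit area.

**Theorem 1.** *For every $b_1>0$ there is $c_\star>0$ such that the following hold whenever $b_1\le b\le c_\star\kappa^2$.*

1. *The pair $(u_b,A_b)$ is unique up to gauge and translation. It has one zero per cell and is invariant, up to gauge, under rotation by $\pi/3$ about a zero.*
2. *There is $H=b+\frac12\log(\kappa/\sqrt b)+O(1)$ such that every configuration on every flat torus, with any flux, satisfies*
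$$
\mathcal E_T(u,A)\ \ge\ e_\triangle|T|+H\,(2\pi N-b|T|).
$$
3. *Equality holds if and only if $(u,A)$ equals $(u_b,A_b)$ up to gauge, translation and rotation.*

In particular, the Abrikosov lattice is the unique minimizer of the energy per unit area among all periodic states of flux density $b$. The lower bound extends to nonperiodic competitors. Let $\mathfrak g$ be the Gibbs density, that is, the integrand of $\mathcal E_T$ with $h^2$ replaced by $(h-H)^2$. Let $\mathfrak g_\triangle$ be its mean for $(u_b,A_b)$.

**Corollary 2.** *For $R\ge1$, every $(u,A)\in H^1(B_R)$ satisfies $\int_{B_R}\mathfrak g\ge\mathfrak g_\triangle|B_R|-C(\kappa,b)R^{3/2}$.*

The constant $c_\star$ is not explicit. Moderate $\kappa$, the range $c_\star\kappa^2<b<\kappa^2$, and the limit $b\to0$ at fixed $\kappa$ are not covered.

### 1.2 Previous results

Existence and stability of lattice solutions, and comparisons among lattice shapes, are due to Odeh, Sigal, Tzaneteas and others [3, 4]. Comparisons with arbitrary competitors were known for limiting problems:

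- Sandier and Serfaty [5] derived a Coulomb renormalized energy for the vortices as $\kappa\to\infty$, with an error $o(1)$ per vortex.
- OpenAI's preprints [6, 7] prove universal optimality of the triangular lattice and its minimality for that renormalized energy. Muratov and Simon [8] announce uniqueness and quantitative rigidity for logarithmic point charges.
- Di Fratta and Slastikov [9] and Cheng [10] use the Gaussian certificate of [6] to obtain the triangular Abrikosov constant in the lowest Landau level.

An error $o(1)$ per vortex cannot exclude a small positive density of defects. To my knowledge, the ground state of the full functional had not been identified for any pair $(\kappa,b)$ with $\kappa>1/\sqrt2$ and $0<b<\kappa^2$.

### 1.3 Method and quoted results

We adapt the strategy of Goldman, Muratov and Serfaty [11] for Ohta–Kawasaki droplets. They split off a nonnegative term measuring the deviation of each droplet from a *corrected* optimal profile. They reduce the remainder to a point-charge energy and use the nonnegative term to control the errors.

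We take the exact lattice solution as the corrected profile. The error then vanishes on the perfect crystal, and we show that it is $o(1)\mathcal D$, where $\mathcal D$ measures squared strain, defects and voids. We also show that the point-charge energy controls $c\mathcal D$. Together these estimates give exact crystallization.

Besides standard elliptic theory, we use three results.

**(UO)** [6, Theorem 1.1] *For every $t>0$, the triangular lattice minimizes the energy per point for the pair potential $e^{-tr^2}$ among periodic planar sets of the same density.*

This result is a recent preprint with a reported Lean formalization. It enters only in Proposition 5. **There is a universal $b_*>0$ such that for $b\le b_*$ our proof does not use (UO).**

**(BC)** The Jerrard–Sandier ball construction [12, Theorem 4.1]. *Fix $0<\tau<1$ and let $\varepsilon$ be small. Suppose that $|u|=1$ outside a compact subset of the plane and that the energy $\mathcal E$, with $\kappa=1/\varepsilon$, is at most $\varepsilon^{-1/2}$. Then $\{|u|\le\frac12\}$ is covered by a finite union $\mathcal B$ of disjoint closed discs of total radius $\tau$. The sum $\bar d$ of their absolute degrees is at most $C\mathcal E/|\log\varepsilon|$, and*
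$$
\frac12\int_{\mathcal B}|\nabla_Au|^2+\tau^2h^2+\frac{(1-|u|^2)^2}{2\varepsilon^2}\ \ge\ \pi\bar d\Big(\log\frac{\tau}{\bar d\varepsilon}-C\Big).
$$
The right side is read as $0$ if $\bar d=0$. The construction takes place inside the discs, so it also applies on a flat torus of injectivity radius greater than $2\tau$.

**(CL)** [13] *Let $U$ be a bounded entire solution of $-\Delta U=U(1-|U|^2)$ with $\int(1-|U|^2)^2<\infty$ that minimizes the energy under compactly supported perturbations. Then $U$ is a unimodular constant or, up to translation, constant phase and conjugation, the radial vortex $u_0=f(r)e^{i\theta}$.* The profile satisfies $f(0)=0$, $f'>0$ on $[0,\infty)$, and $f(\infty)=1$.

### 1.4 Normalization

Identify $\mathbb R^2$ with $\mathbb C$. Put $\Lambda=\mathbb Z+e^{i\pi/3}\mathbb Z$ and $h_0=4\pi/\sqrt3$. Rescale lengths by the lattice spacing $m=\sqrt{h_0/b}$, and put $\varepsilon=1/(\kappa m)$ and $\lambda=|\log\varepsilon|$. The hypotheses of Theorem 1 become
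$$0<m\le m_0,\qquad \varepsilon\le\varepsilon_0(m_0).$$
Up to a linear function of $N$ and $|T|$, the energy becomes
$$
E=F+\frac1{2m^2}\int_T(h-h_0)^2,\qquad F=\frac12\int_T|\nabla_Au|^2+\frac{(1-|u|^2)^2}{2\varepsilon^2}.
$$
A *cell minimizer* is a minimizer of $E$ on $\mathbb R^2/\Lambda$ with $N=1$. Its energy is denoted $E_*$.

Write $\rho=|u|$, $v=\nabla\arg u-A$ and $\nabla^\perp=(-\partial_2,\partial_1)$. If the zeros $a$ of $u$ are nondegenerate of degree one, then $\operatorname{curl}v=2\pi\sum\delta_a-h$. With $\varphi=(h-h_0)/m^2$, critical points of $E$ satisfy
$$
-\Delta\rho+\rho|v|^2=\varepsilon^{-2}\rho(1-\rho^2),\qquad \rho^2v+\nabla^\perp\varphi=0. \tag{1}
$$

The inequalities to be proved are unchanged by passing to a finite cover. We may therefore assume that all tori other than the unit cell have large injectivity radius. We partition each into *tiles* $Q$ of diameter at most $1/2$, each containing a disc of radius $1/8$. The Voronoi cells of a maximal $1/4$-separated set will do.

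Throughout, $o(1)$ tends to zero with $\varepsilon$, uniformly in $m\le m_0$, the torus and the configuration.

## 2. Point configurations

Let $X\subset\mathbb R^2$ be $\Gamma$-periodic with $N\ge0$ points in $T$. Sums over $a$ run over one period, and sums over $a'$ run over $X$. For a radial potential $W$, put
$$
\mathcal I_W(X)=\frac12\sum_a\sum_{a'\ne a}W(a-a'),\qquad \mathcal A=|T|-\frac{\sqrt3}2N .
$$
The constants in §2.1 and §2.2 are universal.

### 2.1 The defect functional

Let $g(r)$ be the area of the intersection of two discs of radius $1/\sqrt3$ whose centres are at distance $r$. It is convex, vanishes for $r\ge2/\sqrt3$, and has $g'=-\sqrt{4/3-r^2}$ below that value. If $n(x)$ counts the points within $1/\sqrt3$ of $x$, then
$$
\Xi:=|T|-\frac\pi3N+\mathcal I_g(X)=\frac12\int_T(n-1)(n-2)\ge0,
$$
with equality for $X=\Lambda$.

Let $n_a=\#(X\cap B(a,3/2))$. Call $a$ *good* if $n_a=7$ and its six neighbours lie within $1/100$ of the six vertices of a regular unit hexagon centred at $a$. For good $a$, let $d_a$ be the least possible maximal error in such a matching. For all other points put $d_a=\sqrt{n_a}$. Define
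$$
\mathcal D(X)=\Xi+\sum_ad_a^2 .
$$
Two points in one tile cannot be good, so the number $n_Q$ of points in a tile satisfies
$$
n_Q^2\le1+\sum_{a\in Q}d_a^2. \tag{2}
$$

For a functional $\mathcal F$ and $c\in\mathbb R$, write $\mathcal F\succeq c\mathcal D$ if there are $\alpha,\beta$ such that
$$
\mathcal F(X)\ge\alpha N+\beta\mathcal A+c\mathcal D(X)\quad\text{for all }X,\text{ with equality for }X=\Lambda .
$$
For the dilates $(1+t)\Lambda$ we have $\mathcal D=O(t^2N)$. So for a pair energy, $\alpha$ is the lattice energy per point and $\beta$ is its derivative with respect to the covolume.

**Charts.** For $L\ge5$, put $D_a(L)=\max\{d_{a'}:|a'-a|\le10L\}$. Call $a$ *$L$-regular* if $D_a(L)\le c_0L^{-2}$, where $c_0$ is a small constant.

A *frame* is a pair $(a,a')$ consisting of a good point and one of its neighbours. There are two moves: turn to the next neighbour counterclockwise, or reverse the pair if $a'$ is good. Both are injective where defined. Each directed edge $e$ of $\Lambda\cap B_{4L}$ is reached from $(0,1)$ by a word $w_e$ of $O(L)$ moves that stays in $B_{5L}$.

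Apply these words to a frame $(a,a')$ at an $L$-regular point, and put $\theta=(a'-a)/|a'-a|$. Each move adds $O(D_a(L))$ to the error in direction. We obtain points
$$
x(\ell)=a+\theta(\ell+\xi_\ell)\in X,\qquad |\xi_\ell|\le CL^2D_a(L)\le\tfrac1{100},\qquad \ell\in\Lambda\cap B_{4L}, \tag{3}
$$
with $\xi_0=0$ and $\xi_1\in\mathbb R$. No other point of $X$ lies within $0.9$ of a good point. Hence $x(\ell)$ is independent of the word used, and these points exhaust $X\cap B(a,3L)$. In particular, $\mathcal D(X)=0$ exactly when $X$ is a rigid copy of $\Lambda$.

For $L'\ge L$ we have
$$
\sum_{a\text{ not }L\text{-regular}}\#(X\cap B(a,L'))\le CL'^{10}\mathcal D. \tag{4}
$$
Indeed, by (2), a tile containing a non-regular point contributes at most $CL'^4(1+\sum d_{a'}^2)\le CL'^8\sum d_{a'}^2$, where $a'$ ranges within distance $11L'$ of the tile. Summing over tiles gives (4).

The next lemma says that any local functional is affine in $(N,|T|)$ up to $O(\mathcal D)$.

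**Lemma 3.** *Let $\mathsf F$ be a $C^2$ function of $(\xi_\ell)_{0<|\ell|\le2L}$, defined for $|\xi_\ell|\le1/100$, whose partial derivatives of orders $0,1,2$ are bounded by $1$. Let $F_a$ be numbers with $|F_a|\le\#(X\cap B(a,L))$, such that $F_a=\mathsf F(\xi)$ in every chart (3) at every $L$-regular point. Then*
$$
\Big|\sum_aF_a-N\mathsf F(0)-\beta\mathcal A\Big|\le CL^C\mathcal D,
$$
*where $\beta$ depends only on $\mathsf F$ and $|\beta|\le CL^C$.*

*Proof.* For a frame $\mathfrak f=(a,a')$ put $\operatorname{str}\mathfrak f=|a-a'|-1$. Let $S$ be the sum of these strains over all frames. Expanding $g$ at $1$ gives $\Xi=\mathcal A+\frac12g'(1)S+O(\sum d_a^2)$. Therefore
$$
S=2\sqrt3\,\mathcal A+O(\mathcal D). \tag{5}
$$

The three linearized edge strains of a triangle determine its displacement up to an infinitesimal rigid motion. The conditions $\xi_0=0$ and $\xi_1\in\mathbb R$ remove this freedom on a first triangle. Following a chain of $O(L)$ adjacent triangles expresses $\xi_\ell$ as a linear combination of linearized edge strains, with coefficients $O(L^C)$. Linearized and true strains differ by $O(\max|\xi_\ell|^2)$. So Taylor's formula gives, for every frame $\mathfrak f$ at an $L$-regular point $a$,
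$$
F_a=\mathsf F(0)+\sum_{e\subset B_{3L}}c_e\operatorname{str}(w_e\mathfrak f)+O\big(L^CD_a(L)^2\big),
$$
where the coefficients $c_e=O(L^C)$ depend only on $\mathsf F$.

Sum over these frames. Regular points are separated, so the remainders total $O(L^C\mathcal D)$. For each $e$, the map $\mathfrak f\mapsto w_e\mathfrak f$ is injective. Running the word backwards shows that its image contains every frame farther than $CL$ from all non-regular points. By (4),
$$\sum_{\mathfrak f}\operatorname{str}(w_e\mathfrak f)=S+O(L^C\mathcal D).$$
The non-regular points also contribute $O(L^C\mathcal D)$, by (4). Now apply (5). ∎

Splitting a pair potential by a smooth radial partition of unity, we obtain a universal $p$ such that
$$
|W|\le(1+r)^{-p},\quad |W'|+|W''|\le r^{-p}\ \ (r\ge\tfrac12)\qquad\Longrightarrow\qquad\mathcal I_W\succeq-C\mathcal D. \tag{6}
$$

### 2.2 Coercivity

Call $W\in C^2(0,\infty)$ *$t$-steep* if $W'<0$, $W(\infty)=0$, and $t/2\le-W''/W'\le2tr$ for $r\ge0.9$. For large $t$, both $e^{-tr^2/2}$ and the Bessel potential $K_0(tr)$ are $t$-steep. The following argument is in the tradition of Heitmann–Radin and Theil [14].

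**Lemma 4.** *There are $t_0,c>0$ such that $\mathcal I_W\succeq c|W'(1)|\mathcal D$ for every $t$-steep $W$ with $t\ge t_0$.*

*Proof.* **A geometric fact.** There is $\eta\in(0,1/100)$ with the following property. Suppose the points of $X\cap\bar B(a,2/\sqrt3)$ have mutual distances at least $1-\eta$. Then, apart from $a$, there are either at most six of them, or exactly seven, all farther than $1.1$ from $a$.

By compactness it suffices to check this for $\eta=0$. Points at radii $r,r'\in[1,2/\sqrt3]$ subtend an angle at $a$ whose cosine is at most $(r^2+r'^2-1)/(2rr')$, and this expression increases in both variables. The angle therefore exceeds $51.3^\circ$, and it exceeds $52.5^\circ$ if $r\le1.1$. Both $8\cdot51.3$ and $5\cdot51.3+2\cdot52.5$ exceed $360$, which proves the fact.

**The short-range potential.** Normalize $W'(1)=g'(1)$. Let $W_1$ be $W$ times a fixed cutoff equal to $1$ for $r\le1.2$ and $0$ for $r\ge1.3$. By (6), $\mathcal I_{W-W_1}\succeq-Ce^{-ct}\mathcal D$. It remains to treat $W_1$ with a constant independent of $t$.

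Put $U=W_1-g$ and $\nu=-U(1)$. As $t\to\infty$, we have $\nu\to g(1)>0$, and $U\to\infty$ uniformly on $(0,1-\eta]$. On $[0.9,1.1]$, the function $\log(W'/g')$ vanishes at $1$ and has derivative at most $-1$. Convexity gives $g(1.1)<0.4\,g(1)$. Hence, for large $t$,
$$
U(r)\ge-\nu+c(r-1)^2\quad(r\le1.1),\qquad U(r)\ge-\nu/2\quad(r\ge1.1),
$$
and $U\ge0$ for $r\ge2/\sqrt3$. With $\Sigma_a=6\nu+\sum_{a'\neq a}U(|a-a'|)$, we have
$$
\mathcal I_{W_1}=\Xi+\tfrac12\sum_a\Sigma_a-|T|+(\tfrac\pi3-3\nu)N .
$$
Since $\Sigma_a=0$ on $\Lambda$, it suffices to prove $\sum\Sigma_a\ge c\sum d_a^2$.

**Counting.** Call a pair *close* if its distance is less than $1-\eta$, and let $P$ be the number of close pairs. Call $a$ *crowded* if $B(a,2)$ contains a close pair. Any two points of a tile are close. So, as in (4), the sum of $n_a$ over points within distance $4$ of a close pair is at most $CP$. For large $t$ it follows that
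$$
\sum_a\Sigma_a\ge P+\sum_{a\text{ uncrowded}}\Sigma_a .
$$
For uncrowded $a$, the geometric fact leaves two possibilities. Either $\Sigma_a\ge\nu/2$, or exactly six other points lie within $2/\sqrt3$, all of them lie within $1.1$, and $\Sigma_a\ge c\sum(|a-a'|-1)^2$ over these six.

Points within distance $4$ of a close pair contribute at most $CP$ to $\sum d_a^2$. For any other point, $n_a\le C$. Put $\epsilon_a^2=\sum_{|a'-a|<2}\Sigma_{a'}$, a sum over uncrowded points. It remains to show $d_a\le C\epsilon_a$, and we may assume that $\epsilon_a$ is small.

Then $a$ has six neighbours at distance $1+O(\epsilon_a)$. They are $(1-\eta)$-separated, so consecutive ones are within $1.1$ of each other, and hence at distance $1+O(\epsilon_a)$. They form a regular hexagon up to $O(\epsilon_a)$. Any further point of $B(a,3/2)$ would lie within $0.9$ of one of these seven points, which is excluded. Thus $d_a\le C\epsilon_a$. ∎

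Enlarge $t_0\ge1$ so that both examples above are $t$-steep for $t\ge t_0$.

**Proposition 5.** *For every $m>0$, $\mathcal I_{K_0(m\,\cdot)}\succeq ce^{-m^2}\mathcal D$.*

*Proof.* For $m\ge t_0$ this follows from Lemma 4, without (UO). In general, use
$$
K_0(mr)=\frac12\int_0^\infty e^{-tr^2/2}\,e^{-m^2/(2t)}\,\frac{dt}t .
$$
The Gaussian energy per point of a triangular lattice is a convex function of its covolume. Thus (UO) gives $\mathcal I_{e^{-tr^2/2}}\succeq0$ for every $t$. On $[t_0,2t_0]$, Lemma 4 improves this to $\succeq c\mathcal D$. Integrate in $t$. ∎

This gives the threshold $b_*=h_0/t_0^2$ mentioned in §1.3.

### 2.3 A screened field

For small $m$, we replace the long-range field by a short-range one that is still exact on $\Lambda$. Let $m_*\in(0,1)$ be a universal constant chosen below, and put $m_1=\max(m,m_*)$. Let $\chi_0$ be a radial cutoff equal to $1$ on $B_1$ and supported in $B_2$. Define $k$ by
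$$
\hat k(\xi)=2\pi\Big(\frac{\chi_0(\xi)}{|\xi|^2+m_1^2}+\frac{1-\chi_0(\xi)}{|\xi|^2+m^2}\Big).
$$
Then
$$
k=K_0(m_1|\cdot|)+k_1,\qquad(-\Delta+m^2)k=2\pi(\delta_0-k_2),\qquad\hat k_2=\chi_0\frac{m_1^2-m^2}{|\xi|^2+m_1^2}\ge0 .
$$
If $m\ge m_*$, then $k_1=k_2=0$. Otherwise $\hat k_1$ is a symbol of order $-4$ with seminorms $O(m_*^2)$. In either case, $k$ is smooth away from $0$ and decays rapidly with all derivatives, uniformly for $m\le m_0$.

Put
$$
\varphi_X=\sum_{a'}k(\cdot-a')-\tfrac2{\sqrt3}\hat k(0),\qquad V_X=-\nabla^\perp\varphi_X .
$$
Nonzero reciprocal vectors of $\Lambda$ have length at least $4\pi/\sqrt3>2$. Hence $\varphi_\Lambda$ has mean zero and
$$
(-\Delta+m^2)\varphi_\Lambda=2\pi\sum_{\ell\in\Lambda}\delta_\ell-h_0. \tag{7}
$$

With $h=-\operatorname{curl}v$ on $T\setminus X$, define
$$
\mathcal L(\rho,v,\varphi)=\int_{T\setminus X}\frac{|\nabla\rho|^2+\rho^2|v|^2}2+\frac{(1-\rho^2)^2}{4\varepsilon^2}+\varphi(h-h_0)-\frac{m^2}2\varphi^2 .
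$$
Let $\mathcal L_0(X)$ be the finite part of $\mathcal L(1,V_X,\varphi_X)$: remove discs of radius $t$ about the points, add $\pi N\log t$, and let $t\to0$.

**Proposition 6.** *There are $c_1,C_1>0$ depending only on $m_0$ such that $\mathcal L_0\succeq c_1\mathcal D$ with $|\beta|\le C_1$, and*
$$
\sum_Q\big(\|\varphi_X\|_{L^2(Q)}-C_1\big)_+^2\le C_1\mathcal D. \tag{8}
$$

*Proof.* Off $X$ we have $-\operatorname{curl}V_X=\sum(m^2k+2\pi k_2)(\cdot-a')$. Expanding and integrating by parts gives
$$
\mathcal L_0=2\pi\big(\mathcal I_{K_0(m_1\cdot)}+\mathcal I_{k_1}+\mathcal I_{k*k_2}\big)+\alpha_0N+\beta_0|T|,
$$
with $\alpha_0,\beta_0$ bounded.

The Fourier transform of $k*k_2$ is nonnegative and supported in $B_2$. Poisson summation gives
$$
2\mathcal I_{k*k_2}\ge\hat k(0)\hat k_2(0)N^2/|T|-N(k*k_2)(0),
$$
with equality on $\Lambda$. Convexity of $N^2/|T|$ yields $\mathcal I_{k*k_2}\succeq0$.

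If $m<m_*$, then (6) gives $\mathcal I_{k_1}\succeq-Cm_*^2\mathcal D$. We fix $m_*$ so small that Proposition 5 absorbs this term. The coefficient $\beta$ is a derivative of uniformly convergent lattice sums, so it is bounded.

Finally, $\|\varphi_X\|_{L^2(Q)}\le C+C\sum_{Q'}(1+\operatorname{dist}(Q,Q'))^{-3}n_{Q'}$, where $Q'$ runs over the lifted tiles. Inequality (8) follows from (2) and Cauchy–Schwarz. ∎

## 3. The vortices of a minimizer

To obtain estimates uniform as $m\to0$, we relax the field energy. For $K\ge1$ and $s\in L^2(T)$, put
$$
E^K(u,A,s)=F+\frac1{2m^2}\int_T(h-h_0-s)^2+K\sum_Q\Big(\|s\|_{L^2(Q)}+\|s\|_{L^2(Q)}^2\Big).
$$
Thus $E^K(u,A,0)=E(u,A)$.

Fix $K$ and $C_0$. A *relaxed minimizer* minimizes $E^K-\mu N$ over all $N,u,A,s$, on a torus of injectivity radius at least $1/\varepsilon$, for some $\mu$ with $|\mu-\pi\lambda|\le C_0$. Relaxed minimizers and cell minimizers exist by the direct method. Both satisfy $|u|\le1$ and $-\nabla_A^2u=\varepsilon^{-2}u(1-|u|^2)$.

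The *Coulomb gauge* on a disc is $A=\nabla^\perp\psi$, where $\Delta\psi=h$ and $\psi=0$ on the boundary.

**Proposition 7.** *There are $C$ and $\delta\in(0,\frac12]$, depending on $m_0,K,C_0$, such that for small $\varepsilon$ every relaxed or cell minimizer has the following properties.*

(a) *For every $x$, $\int_{B(x,1)}h^2+\varepsilon^{-2}(1-\rho^2)^2\le C$.*

(b) *The zero set $X$ is $\delta$-separated. All zeros are nondegenerate of degree $+1$.*

(c) *At each zero $a$, in the Coulomb gauge on a disc of fixed radius and after a constant change of phase, $u(a+\varepsilon\,\cdot)\to u_0$ in $C^1_{\rm loc}$. The supremum of $1-\rho$ on $\{\operatorname{dist}(\cdot,X)\ge R\varepsilon\}$ tends to zero as $\varepsilon\to0$ and then $R\to\infty$.*

*For cell minimizers, $|E_*-\pi\lambda|\le C(m_0)$, the rescaled pair converges to $(u_0,0)$ in every $C^j_{\rm loc}$, and the last assertion of (c) also holds for $\varepsilon|v|$.*

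*Proof.* Choose $\gamma=\gamma(m_0)\in(0,1)$ such that
$$\frac1{2m^2}(h-h_0-s)^2+s^2\ge\frac\gamma2h^2-C.$$
Let $e$ be the integrand of $F$ plus $\frac\gamma2h^2$. Steps 1–3 concern relaxed minimizers. They obtain local bounds by comparison, in the spirit of [15].

**Step 1: capping a circle.** Fix a centre $x$, let $r\ge4$, and put $I(r)=\int_{\partial B_r}e$. We claim that the data on $\partial B_r$ can be joined to the vacuum across a collar of width $2$, on either side, with $\int e\le CI(r)$.

Let $D$ denote the tangential covariant derivative. Define a unit section $\tilde u$ as $u/|u|$, except on those components $J$ of $\{|u|<3/4\}$ on which $\min|u|<1/2$. On such an arc, join the end values with $|D\tilde u|\le\pi/|J|$. Since $\int_J|Du|^2\ge1/(4|J|)$, we get $\int|D\tilde u|^2\le CI$. If $J$ is the whole circle, take any unit section with $|D\tilde u|\le C/r$; the potential term then gives the same bound.

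On the first unit of the collar, interpolate linearly from $u$ to $\tilde u$. Keep the connection form independent of the radius, with no radial component. The potential and the squared radial derivative are bounded by a constant times the original potential.

In the gauge $\tilde u=1$, the tangential potential has squared $L^2$ norm at most $CI$. On the second unit, scale it linearly to zero. This proves the claim. The glued connection has $L^2$ curvature, so it is $H^1$ after a change of gauge.

Capping the restriction to $B_r$ on the outside gives a configuration $(\hat u,\hat A)$ on the plane. Let $2\pi d$ be its flux and $\hat E$ the integral of its density $e$. Capping the restriction to $T\setminus B_r$ on the inside gives a competitor with flux $2\pi(N-d)$, because the two collar fluxes cancel. For this competitor take $s=h-h_0$ inside $B_r$, and leave $s$ unchanged outside. Minimality and the triangle inequality on each tile give
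$$
\hat E\le\mu d+CI(r)+Cr^2 . \tag{9}
$$
Also $|d|\le Cr\|\hat h\|_{L^2}$.

**Step 2: a crude bound.** These two inequalities give
$$
\hat E\le CI(r)+Cr^2\lambda^2. \tag{10}
$$
Thus $\Phi_x(r)=\int_{B(x,r)}e$ satisfies $\Phi_x\le C\Phi_x'+Cr^2\lambda^2$. Integrating from $4$ to $L$ gives
$$
\Phi_x(4)\le Ce^{-L/C}\Phi_x(L)+C\lambda^2\le CL^2e^{-L/C}\sup_{x'}\Phi_{x'}(4)+C\lambda^2 .
$$
Taking $L$ large and fixed yields $\sup_x\Phi_x(4)\le C\lambda^2$.

**Step 3: a circle of bounded energy.** Suppose $4\le r\le2\lambda$ and $I(r)\le\lambda^7$. By (10), (BC) applies to $(\hat u,\hat A)$. Use it with $\tau=\sqrt\gamma/10$ and with $2\varepsilon$ in place of $\varepsilon$, a device from [16]. This gives $|d|\le\bar d\le C\lambda^7$ and
$$
\hat E\ge\pi\bar d\big(\lambda-\log(2+\bar d)-C\big)+\tfrac12\Theta, \tag{11}
$$
where, for the capped configuration,
$$
\Theta=\int_{\mathbb R^2\setminus\mathcal B}e+\int_{\mathcal B}\frac\gamma2\hat h^2+\frac{(1-|\hat u|^2)^2}{4\varepsilon^2}.
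$$
Combining (9) and (11),
$$
\pi\lambda(\bar d-d)+\tfrac12\Theta\le CI(r)+Cr^2+C\bar d\log(2+\bar d).
$$
If $\bar d\ge2|d|$, the first term absorbs the last. Otherwise the last term is at most $C|d|^{3/2}\le\frac14\Theta+Cr^6$, since $d^2\le Cr^2\Theta$. In both cases
$$
\Theta\le C_2I(r)+Cr^6. \tag{12}
$$

Put $L=2C_2+4$. The radii of circles meeting $\mathcal B$ form a set of measure at most $1$. So if $r\ge3L$, there is $r'\in[r-2L,r-L]$ with
$$I(r')\le\tfrac12I(r)+Cr^6.$$
By Step 2, we can start from a radius in $[\lambda,2\lambda]$ with $I\le C\lambda^3$. Along the iteration $I\le C\lambda^6\le\lambda^7$. After at least $c\lambda$ steps we reach $r\in[L,3L)$ with
$$
I(r)\le C2^{-c\lambda}\lambda^3+C\sum_{j\ge0}2^{-j}(5L+2Lj)^6\le C.
$$
At this radius, (12) and (9) give
$$
\Theta\le C,\qquad\hat E\le\pi\lambda d+C. \tag{13}
$$
This proves (a). Moreover $|u|=1-o(1)$ on this circle, so the cap contains no zeros.

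For a cell minimizer, test with $h=h_0$, with $v$ the rotated gradient of the periodic Green function, and with $\rho=\min(1,\operatorname{dist}(\cdot,\Lambda)/\varepsilon)$. This gives $E_*\le\pi\lambda+C$. Inequality (11) holds on the unit cell, with $1\le\bar d\le C$. It gives $E_*\ge\pi\lambda-C$ and (13) with $d=1$.

**Step 4: blow-up.** Rescale by $\varepsilon$ about arbitrary points, in the Coulomb gauge on a disc of fixed radius. The rescaled potential $\tilde A=\varepsilon A(x+\varepsilon\,\cdot)$ satisfies
$$
\|\tilde A\|_{L^8}\le C\varepsilon^{3/4}\|h\|_{L^2}, \tag{14}
$$
with $h$ restricted to that disc. Elliptic estimates bound the rescaled $u$ in $W^{2,4}_{\rm loc}$. Its $C^1_{\rm loc}$ limits are locally minimizing and have finite potential energy by (a), so (CL) applies.

It follows that zeros are nondegenerate, have degree $\pm1$, and lie at mutual distances much larger than $\varepsilon$. Their number in a unit disc is bounded, by (a). Assertion (c) holds up to conjugation. For cell minimizers, the second equation in (1) lets us bootstrap to every $C^j_{\rm loc}$, which gives the additional assertions.

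**Step 5: degrees and separation.** Consider any sequence with $\varepsilon\to0$ and the configurations in (13). Take an annulus with radii $\varepsilon\le t<t'\le1$ on which $\rho\ge1/2$ and the degree is $n$. Integrate
$$\tfrac12\rho^2|v|^2\ge n\,v\cdot\nabla\theta-\tfrac12n^2\rho^{-2}|\nabla\theta|^2.$$
The circulation of $v$ on a circle of radius $r$ is $2\pi n+O(r)$, and $\|1-\rho^2\|_{L^2}\le C\varepsilon$. So the annulus carries energy at least $\pi n^2\log(t'/t)-C$.

After passing to a subsequence, there are scales $\varepsilon=\tau_0\ll\tau_1\ll\dots\ll\tau_J=1$ such that each distance between zeros is comparable to one of $\tau_1,\dots,\tau_J$. At level $j<J$, group the zeros at distance $O(\tau_j)$ into clusters. Surround each cluster by an annulus with radii $C\tau_j$ and $c\tau_{j+1}$. All these annuli are disjoint. At each level the cluster degrees $n$ sum to $d$, so (13) gives
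$$
\sum_{j<J}\ \sum_{\text{clusters}}(n^2-n)\log(\tau_{j+1}/\tau_j)\le C .
$$
Every cluster therefore has degree $0$ or $1$. At level $0$, this says that all zeros have degree $+1$. Consequently no cluster contains two zeros. The sequence and the centres were arbitrary, so (b) follows. ∎

From now on, constants may depend on $m_0,K,C_0$.

## 4. Splitting off the cores

We first record the nondegeneracy of the radial vortex, known from [17], in the form we need.

**Lemma 8.** *Let $p,q$ be real, locally bounded on $\mathbb R^2$, and locally $H^1$ away from $0$. Put*
$$
\mathcal N_\infty=\int f^2(|\nabla p|^2+|\nabla q|^2)+2f^4p^2,\qquad\mathcal C_\infty=4\int\frac{f^2}{r^2}\,p\,\partial_\theta q .
$$
*If $\mathcal N_\infty<\infty$ and $\mathcal N_\infty+\mathcal C_\infty\le0$, then $p=0$.*

*Proof.* Angular Fourier series decompose the sum into positive multiples of
$$
\int_0^\infty f^2\Big(P'^2+S'^2+\frac{j^2(P^2+S^2)-4jPS}{r^2}+2f^2P^2\Big)r\,dr,\qquad j\ge0,
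$$
where $P$ and $S$ are coefficients of $p$ and $q$. For $j\ne1$, this is at least $\int2f^4P^2r\,dr$.

For $j=1$, the positive pair $(P_0,S_0)=(f'/f,1/r)$ solves the Euler–Lagrange system, as one checks by differentiating the equation for $f$. Write $P=\alpha P_0$ and $S=\beta S_0$. For pairs with compact support in $(0,\infty)$, the form equals
$$
\int_0^\infty f^2\Big(P_0^2\alpha'^2+S_0^2\beta'^2+\frac{2P_0S_0}{r^2}(\alpha-\beta)^2\Big)r\,dr .
$$
Since $\int f^2r^{-2}(P^2+S^2)r\,dr<\infty$, dyadic cutoffs at $0$ and $\infty$ converge in the form norm. By Fatou's lemma, the last expression is a lower bound in general. It vanishes only if $\alpha$ is constant. Since $P$ is bounded at $0$ and $P_0$ is not, this forces $P=0$. ∎

Let $(u,A)$ be a relaxed or cell minimizer with zero set $X$. Put $r_0=\delta/10$, $B_a=B(a,r_0)$ and $\Omega=T\setminus\bigcup B_a$. A *comparison state* is a triple $(\bar\rho,\bar v,\bar\varphi)$, smooth off $X$, with two properties:

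- On $\Omega$, $\bar\rho=1+o(1)$ and $\varepsilon|\bar v|=o(1)$.
- On $B_a$, it equals $(\rho^a,v^a+w_a,\varphi^a+\omega_a)$. Here $(u^a,A^a)$ is a rigidly moved cell minimizer vanishing at $a$, the function $\omega_a$ is smooth, $w_a=-\nabla^\perp\omega_a$, and $|w_a|\le C$.

Its residuals in (1) are
$$
\mathcal S=\bar\rho\big(-\Delta\bar\rho+\bar\rho|\bar v|^2-\varepsilon^{-2}\bar\rho(1-\bar\rho^2)\big),\qquad\mathcal J=\bar\rho^2\bar v+\nabla^\perp\bar\varphi .
$$
Write $\rho=\sigma\bar\rho$ and $v=\bar v+y$. By Proposition 7(c), $\sigma=1+o(1)$ uniformly, including near the zeros. Put
$$
\mathcal N=\bar\rho^2|\nabla\sigma|^2+\rho^2|y|^2+\frac{\bar\rho^4(\sigma^2-1)^2}{2\varepsilon^2},\qquad\Delta_a=\|w_a\|_{L^\infty(B_a)}+\|h-h^a\|_{L^2(B_a)} .
$$

**Proposition 9.** *For small $\varepsilon$,*
$$
\mathcal L(\rho,v,\bar\varphi)-\mathcal L(\bar\rho,\bar v,\bar\varphi)\ge c\int_T\mathcal N-C\varepsilon\sum_a\Delta_a^2-C\int_\Omega\big(\varepsilon^2\mathcal S^2+|\mathcal J|^2\big).
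$$

*Proof.* We use a splitting of Lassoued–Mironescu type [18]. Note that
$$|\nabla\rho|^2-|\nabla\bar\rho|^2=\bar\rho^2|\nabla\sigma|^2+\nabla\bar\rho\cdot\nabla\big((\sigma^2-1)\bar\rho\big).$$
Since $\sigma$ is bounded, integration by parts produces no terms at $X$. The distribution $\operatorname{curl}y$ has no point masses, so the field terms differ by $\int\nabla^\perp\bar\varphi\cdot y$. Hence twice the left side equals
$$
\int_T\mathcal N+\mathcal C+(\sigma^2-1)\mathcal S+2\mathcal J\cdot y,\qquad\mathcal C=2(\sigma^2-1)\bar\rho^2\bar v\cdot y. \tag{15}
$$
Wherever $\bar\rho\ge1/2$,
$$
|\mathcal C|\le C\varepsilon|\bar v|\,\mathcal N. \tag{16}
$$
This and Young's inequality handle $\Omega$.

Now fix $a$ and drop it from $w_a$ and $\Delta_a$. Put $\nu^2=\int_{B_a}\mathcal N$ and $M=\nu+\varepsilon^{3/4}\Delta$.

**Step 1: pointwise bounds.** Put both solutions in the Coulomb gauge on $B_a$, and use the variable $\xi=(x-a)/\varepsilon$. Their degrees agree, so $u=u^a\sigma e^{iq}$ with $q$ single-valued. Adjust the constant phase so that $q$ has mean zero on $\{1<|\xi|<2\}$. On each fixed disc $B_R$ in this variable, $q\to0$ uniformly and $\bar\rho$ is comparable to $|\xi|$. By (14), applied to the difference of the potentials,
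$$
\nabla_\xi q-\varepsilon y=\varepsilon w+(\tilde A-\tilde A^a),\qquad \|\varepsilon w\|_{L^8(B_R)}+\|\tilde A-\tilde A^a\|_{L^8(B_R)}\le C_R\,\varepsilon^{3/4}\Delta. \tag{17}
$$
Use Hardy's inequality $\int G^2\le\int|\xi|^2|\nabla G|^2$, valid for bounded compactly supported $G$, and Poincaré's inequality on annuli. They give
$$\|\sigma-1\|_{L^2(B_{2R})}+\|q\|_{L^2(B_{2R})}\le C_RM.$$
Thus $\|u-u^a\|_{L^2(B_{2R})}\le C_RM$.

Both functions are bounded in $C^1(B_{2R})$ and solve $-\nabla_{\tilde A}^2u=u(1-|u|^2)$ with their respective divergence-free potentials. Subtracting the equations and using (17) and interior $W^{2,4}$ estimates gives $\|u-u^a\|_{C^1(B_R)}\le C_RM$. The difference vanishes at $0$, so we may divide by $u^a$:
$$
|\sigma-1|+|q|+|\xi||\nabla_\xi q|\le C_RM\quad\text{on }B_R. \tag{18}
$$
In the original variables, (17) and (18) imply $\int_{B(a,R\varepsilon)}|y|\le C_R\,\varepsilon M$. Together with $\bar\rho|\bar v|\le C/\varepsilon$ and (16), this gives $\int_{B_a}|\mathcal C|\le CM^2$.

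**Step 2: coercivity.** We claim that, for some $c>0$ and all small $\varepsilon$,
$$
\int_{B_a}(\mathcal N+\mathcal C)\ge c\nu^2-\varepsilon\Delta^2. \tag{19}
$$
Suppose this fails along a sequence with $c\to0$ and $\varepsilon\to0$. Then $\nu>0$ and $\varepsilon\Delta^2\le CM^2$. Hence $\varepsilon^{3/4}\Delta=o(\nu)$.

By (18), after passing to a subsequence, $(\sigma-1)/\nu$ and $q/\nu$ converge in $L^2_{\rm loc}(d\xi)$ to locally bounded functions $p_\infty,q_\infty$. By (17), $\bar\rho\,\varepsilon y/\nu$ converges weakly to $f\nabla q_\infty$. Moreover, $\varepsilon\bar\rho\bar v\to f\nabla\theta$ boundedly almost everywhere.

Lower semicontinuity gives $\mathcal N_\infty\le1$ for the limit pair. The cross term converges on each $B_R$, and its tails are uniformly small by (16) and Proposition 7. Thus $\nu^{-2}\int_{B_a}\mathcal C\to\mathcal C_\infty$, and
$$\mathcal N_\infty+\mathcal C_\infty\le1+\mathcal C_\infty\le0.$$
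Lemma 8 gives $p_\infty=0$, so $\mathcal C_\infty=0$. This is a contradiction.

**Step 3: the linear terms.** On $B_a$, equations (1) give
$$\mathcal S=\bar\rho^2(2v^a\cdot w+|w|^2),\qquad\mathcal J=(\bar\rho^2-1)w.$$
Fix a large $R$. Inside $B(a,R\varepsilon)$, use Step 1. Outside, use Cauchy–Schwarz with $\|\bar\rho v^a\|_{L^2}\le C\sqrt\lambda$ and $\|1-\bar\rho^2\|_{L^2}\le C\varepsilon$. The last two terms of (15) contribute at most
$$C\varepsilon\sqrt\lambda\,M\Delta\le\tfrac c2\nu^2+C\varepsilon\Delta^2$$
in absolute value. Combine this with (19) and sum over $a$. ∎

**Lemma 10.** *The cell minimizer vanishing at $0$ is unique up to gauge and invariant under rotation by $\pi/3$. Denote its fields by $\rho_*,v_*,\varphi_*$, and put*
$$z_*=v_*-V_\Lambda,\qquad\zeta_*=\varphi_*-\varphi_\Lambda.$$
*Then $\zeta_*=o(1)$ in $W^{1,3/2}(\mathbb R^2/\Lambda)$. Away from $\Lambda$, in every $C^j_{\rm loc}$,*
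$$
\log\rho_*=O(\varepsilon^2),\qquad z_*=o(1),\qquad\zeta_*=o(1). \tag{20}
$$

*Proof.* By Proposition 7(b), a cell minimizer has exactly one zero. Given two that vanish at $0$, use one as a comparison state for the other. Then $w$, $\mathcal S$ and $\mathcal J$ vanish. Their energy difference is the left side of Proposition 9 plus $\|h-\bar h\|_{L^2}^2/(2m^2)$. Hence
$$
0\ge c\int\mathcal N+\Big(\frac1{2m_0^2}-C\varepsilon\Big)\|h-\bar h\|_{L^2}^2 .
$$
They therefore have the same $\rho$ and $v$, and are gauge equivalent. Uniqueness implies the symmetry.

By (1) and (7), the mean-zero function $\zeta_*$ satisfies
$$
(-\Delta+m^2)\zeta_*=\operatorname{curl}\big((\rho_*^2-1)v_*\big),\qquad z_*=(1-\rho_*^2)v_*-\nabla^\perp\zeta_* .
$$
On $B_{R\varepsilon}$ we have $|v_*|\le C/|x|$. Outside it, $\|1-\rho_*^2\|_{L^6}\|v_*\|_{L^2}\le C\varepsilon^{1/3}\sqrt\lambda$. Thus $(\rho_*^2-1)v_*\to0$ in $L^{3/2}$, and $\zeta_*\to0$ in $W^{1,3/2}$.

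For (20) we bootstrap as in [19], on successively smaller discs away from $\Lambda$. There $\rho_*\to1$ uniformly and
$$-\operatorname{div}(\rho_*^{-2}\nabla\varphi_*)+m^2\varphi_*=-h_0.$$
So $\varphi_*$ is bounded in $W^{1,8}$. The function $\psi=1-\rho_*$ solves
$$
-\Delta\psi+\varepsilon^{-2}\psi(1-\psi)(2-\psi)=\rho_*|v_*|^2, \tag{21}
$$
and its derivatives are polynomially bounded in $1/\varepsilon$, by the blow-up estimates.

Suppose $-\Delta G+\varepsilon^{-2}c(x)G=G_1$, with $1\le c\le3$ and $G$ polynomially bounded. Kato's inequality and comparison with the Green function of $-\Delta+\varepsilon^{-2}$ give the interior estimate
$$
\varepsilon^{-2}\|G\|_{L^t}+\|\Delta G\|_{L^t}\le C(\|G_1\|_{L^t}+1),\qquad t\in\{4,\infty\}.
$$
With $t=4$, this bounds $\rho_*$ in $C^{1,1/2}$. Schauder estimates then bound $v_*$ in $C^{1,1/2}$. With $t=\infty$, we obtain a bound on $\varepsilon^{-2}\psi$.

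Assume inductively that $\varepsilon^{-2}\psi$ is bounded in $C^j$ and that $\rho_*,v_*$ are bounded in $C^{j+1,1/2}$. Differentiating (21) $j+1$ times gives an equation of the above type with bounded right side. The estimate with $t=\infty$, followed by Schauder estimates for $\varphi_*$, completes the induction. Interpolation now gives (20). ∎

## 5. Transplanting the lattice solution

Let $X$ be any $\delta$-separated periodic set. For $a\in X$, put
$$Z_a=\sum_{|a'-a|<3/2}(a'-a)^6.$$
Choose $\theta_a$ with $\theta_a^6=Z_a/|Z_a|$, or $\theta_a=1$ if $Z_a=0$. Let $\Lambda_a,\rho^a,z^a,\zeta^a$ be the images of $\Lambda,\rho_*,z_*,\zeta_*$ under the rigid motion $x\mapsto a+\theta_ax$. By Lemma 10, they do not depend on the choice of sixth root.

Let $\chi$ be a radial mollification, at radius $1/10$, of the indicator of the Voronoi cell of $\Lambda$. Let $\eta$ be a radial cutoff equal to $1$ on $B_{r_0}$ and supported in $B_{2r_0}$. Put
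$$
\psi_a(x)=\eta(x-a)+\Big(1-\sum_{a'}\eta(x-a')\Big)\chi\big(\theta_a^{-1}(x-a)\big).
$$
With sums over all of $X$, define
$$
\log\bar\rho=\sum\psi_a\log\rho^a,\qquad\bar v=V_X+\sum\psi_az^a,\qquad\bar\varphi=\varphi_X+\sum\psi_a\zeta^a. \tag{22}
$$
By Lemma 10, this has the two properties of a comparison state, with $\omega_a=\varphi_X-\varphi_{\Lambda_a}$. Also $\|\bar\varphi-\varphi_X\|_{L^2(Q)}=o(1)$ on each tile. If $X$ is a rigid copy of $\Lambda$, then $\sum\psi_a=1$ and (22) is exactly the lattice solution.

**Proposition 11.** *There is $\beta$, independent of $X$ and $T$, with $|\beta|\le C_1+o(1)$, such that*
$$
\mathcal L(\bar\rho,\bar v,\bar\varphi)\ge E_*N+\beta\mathcal A+(c_1-o(1))\mathcal D. \tag{23}
$$
*Moreover,*
$$
\sum_a\|\omega_a\|_{C^1(B_a)}^2\le C\mathcal D,\qquad\int_\Omega\big(\varepsilon^2\mathcal S^2+|\mathcal J|^2\big)\le o(1)\mathcal D. \tag{24}
$$

*Proof.* **The energy.** Let $\mathcal R$ be the integrand of $\mathcal L(\bar\rho,\bar v,\bar\varphi)$ minus that of $\mathcal L(1,V_X,\varphi_X)$. It vanishes at distance greater than $0.7$ from $X$.

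Put $\tilde\eta_a=\eta(2(\cdot-a))$. Let $G$ be a radial cutoff equal to $1$ on $B_{0.8}$ and supported in $B_1$, and put $G_a=G(\cdot-a)$. Distribute $\mathcal R$ among the points using the weights
$$
\tilde\eta_a+\Big(1-\sum_{a'}\tilde\eta_{a'}\Big)\frac{G_a}{\sum_{a'}G_{a'}} .
$$
On $B_a$, expansion using (1) and (7) shows that $\mathcal R$ differs from its value for $X=\Lambda_a$ by
$$
\nabla\zeta^a\cdot\nabla\omega_a+\zeta^a\Delta\omega_a-\tfrac12\big(1-(\rho^a)^2\big)|\nabla\omega_a|^2. \tag{25}
$$
Consequently,
$$
\mathcal L(\bar\rho,\bar v,\bar\varphi)=\mathcal L_0(X)+\alpha_1N+\sum_aF_a,
$$
with $\alpha_1$ independent of $X$. Here $F_a$ is the integral of (25) against $\tilde\eta_a$, plus the integral of $\mathcal R$ against the second part of the weight.

In coordinates attached to $(a,\theta_a)$, the coefficients in (25) are independent of $X$ and are $o(1)$ in $L^1$. The function $\omega_a$ is smooth there, and depends smoothly on the positions and on $\theta_a$, with uniform bounds.

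The second integral stays at distance at least $r_0/2$ from the points. By (20), each of its terms contains a factor that is $o(1)$ in every $C^j$, and the other factors are bounded in every $C^j$. In particular, the potential term is $O(\varepsilon^2)$.

Thus $F_a=o(1)$ for every $\delta$-separated $X$, as are its first two derivatives in the positions and orientations. In a chart (3), the nearby $Z_{a'}$ stay away from zero. The orientations are then smooth, rotation-equivariant functions of the positions.

Define $F_a^L$, for integers $L\ge5$, by multiplying each term $k(\cdot-a')$ of $\varphi_X$ by $G((a'-a)/L)$ in the formula for $F_a$. Then
$$F_a=F_a^5+\sum_{L>5}(F_a^L-F_a^{L-1}).$$
By the rapid decay of $k$, for any fixed $p$ the term of range $L$ is $o(1)L^{-p}$ times a family satisfying Lemma 3. Taking $p$ large and summing gives
$$
\sum_aF_a=\alpha_2N+\beta_2\mathcal A+o(1)\mathcal D,
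$$
where $\alpha_2,\beta_2=o(1)$ are independent of $X$. Proposition 6 now gives (23). The coefficient of $N$ is $E_*$ because equality holds at $X=\Lambda$.

**The residuals.** Put $D(x)^2=\sum_{a'}(1+|x-a'|)^{-4}d_{a'}^2$. Then
$$
\int_TD^2+\sum_aD(a)^2\le C\mathcal D,\qquad D_a(L)\le CL^2D(a).
$$
If $a$ is good, $\theta_a$ agrees with the direction of any frame at $a$ up to $O(d_a)$, modulo $\pi/3$.

Split $k$ smoothly into annular pieces. On the part of $B(a,1)$ where $a$ is a nearest point, the piece of range $L$ contributes at most $C_pL^{-p}D_a(L)$ to $|\omega_a|+|\nabla\omega_a|$, for any $p$, provided we stay a fixed distance from $\Lambda_a\setminus\{a\}$. This follows from (3) if $a$ is $L$-regular, and from separation and $D_a(L)>c_0L^{-2}$ otherwise. Summing gives
$$
|\omega_a|+|\nabla\omega_a|\le CD(a). \tag{26}
$$
This holds on $B_a$ for every $a$, and on the whole Voronoi cell of $a$ if $a$ is $5$-regular. The first estimate in (24) follows.

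Let $x\in\Omega$ and let $a$ be a nearest point of $X$. If $X$ is empty, both residuals vanish. Otherwise, note that
$$
\mathcal J=(\bar\rho^2-1)\bar v+\sum\psi_{a'}z^{a'}+\nabla^\perp\sum\psi_{a'}\zeta^{a'} .
$$
By (20), $\mathcal S(x)$ is a bounded Lipschitz function of $V_X(x)$ and of the nearby positions and orientations, uniformly in $\varepsilon$. The same holds for $\mathcal J(x)$, with bound and Lipschitz constant $o(1)$. We claim that
$$
|\mathcal S(x)|\le CD(x),\qquad|\mathcal J(x)|\le o(1)D(x).
$$

If $a$ is $5$-regular, then $|x-a|<1$. Both residuals vanish for $\Lambda_a$, so the claim follows from (3) and (26).

If $a$ is not $5$-regular, then $D(x)\ge c(1+|x-a|)^{-2}$. For $|x-a|\le1$ the uniform bounds suffice. For $|x-a|>1$ we have $\mathcal J=0$, and $\mathcal S=|V_X|^2$ decays rapidly in $|x-a|$.

Squaring and integrating proves the second estimate in (24). ∎

## 6. Proofs of the main results

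*Proof of Theorem 1.* Part 1 is contained in Lemma 10. For the rest, choose the constants in the following order:

1. Take $c_1,C_1$ from Proposition 6 and put $K=1+C_1+C_1/c_1$.
2. Choose $C_0=C_0(m_0)$ with $|E_*-\pi\lambda|+C_1+1\le C_0$ for all small $\varepsilon$.
3. Take $\delta$ from Proposition 7.
4. Take $\varepsilon$ small.

With $\beta$ from Proposition 11, put $\mu=E_*-\frac{\sqrt3}2\beta$. Then $|\mu-\pi\lambda|\le C_0$ and $E_*N+\beta\mathcal A=\mu N+\beta|T|$.

Let $(u,A,s)$ be a relaxed minimizer for this $\mu$. Its zero set $X$ is $\delta$-separated and has exactly $N$ points. Form the state (22), and put $Y=h-h_0-s-m^2\bar\varphi$. Completing the square gives
$$
E^K=\mathcal L(\rho,v,\bar\varphi)+\frac{\|Y\|_{L^2}^2}{2m^2}+K\sum_Q\big(\|s\|_{L^2(Q)}+\|s\|_{L^2(Q)}^2\big)-\int_Ts\bar\varphi .
$$
By (8) and the choice of $K$, the last two terms together are at least
$$
\frac K2\|s\|_{L^2}^2-\frac1{2K}\sum_Q\big(\|\bar\varphi\|_{L^2(Q)}-K\big)_+^2\ \ge\ \frac K2\|s\|_{L^2}^2-\frac{c_1}2\mathcal D .
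$$
On $B_a$ we have $h-h^a=Y+s+m^2\omega_a$. So (24) gives
$$\sum_a\Delta_a^2\le C\big(\mathcal D+\|Y\|_{L^2}^2+\|s\|_{L^2}^2\big).$$
Now apply Propositions 9 and 11. For small $\varepsilon$ all errors are absorbed, and
$$
E^K-\mu N-\beta|T|\ \ge\ c\Big(\mathcal D(X)+\int_T\mathcal N\Big)\ \ge\ 0. \tag{27}
$$

Take any configuration on any torus, and lift it to a finite cover of injectivity radius at least $1/\varepsilon$. With $s=0$, it competes in the relaxed problem. Thus (27) gives
$$E\ge\mu N+\beta|T|.$$
The lattice solution attains equality. Undoing the normalization gives part 2, with $H=b+\mu/(2\pi)$.

If equality holds, the lifted configuration with $s=0$ is itself a relaxed minimizer. Then (27) forces $\mathcal D(X)=0$ and $\mathcal N=0$. The first condition makes $X$ a rigid copy of $\Lambda$, so (22) is a rigid copy of the lattice solution. The second gives $\rho=\bar\rho$ and $v=\bar v$, which is gauge equivalence. This proves part 3. ∎

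*Proof of Corollary 2.* Part 2 of Theorem 1 says that $\int_T\mathfrak g\ge\mathfrak g_\triangle|T|$ on every torus. We may assume that $R$ is large, that $|u|\le1$ by truncation, and that $\int_{B_R}\mathfrak g\le\mathfrak g_\triangle|B_R|$. Choose $r\in[R-\sqrt R,R]$ with $\int_{\partial B_r}\mathfrak g\le CR^{3/2}$.

On a large torus compatible with the lattice, use $(u,A)$ in $B_r$ and $(u_b,A_b)$ outside $B_{r+4}$. Join both to the vacuum by Step 1 of Proposition 7, at a cost of at most $CR^{3/2}$. Since $\mathfrak g\ge0$,
$$
\mathfrak g_\triangle|T|\le\int_{B_R}\mathfrak g+\mathfrak g_\triangle\big(|T|-|B_{r+4}|\big)+CR^{3/2}.
$$
As $|B_{r+4}|\ge|B_R|-CR^{3/2}$, the claim follows. ∎
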